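\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\wh}{\widehat}

\title[Euler characteristic of convex projective manifolds]{Ideal angle defects, Euler characteristic, and simplicial volume of convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

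\begin{document}

\begin{abstract}
Gromov asked whether a closed aspherical manifold with zero simplicial volume has zero Euler characteristic. For closed convex projective $d$-manifolds, Bucher, Francaviglia and Rago answered this with the inequality $|\chi(M)|\le\frac{d+2}{4}\|M\|$. We prove that in every even dimension
$0\le(-1)^{d/2}\chi(M)\le\frac1d\|M\|$,
and that in every dimension the $L^2$-Betti numbers of $M$ vanish outside the middle degree. In particular, the Hopf--Thurston and Singer conjectures hold for closed convex projective manifolds. For manifolds with an immersed straightening we replace the constant $\frac{d+2}{4}$ by $1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The simplicial volume $\|M\|$ of a closed oriented manifold is the infimum of the $\ell^1$-norms of its real fundamental cycles \cite{Gr82}. For a non-orientable manifold one takes half the value on the orientation cover. One of the main open problems about this invariant is the following.

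\begin{question}[{\cite[p.~232]{Gr93}}]\label{q:gromov}
Let $M$ be a closed aspherical manifold with $\|M\|=0$. Must $\chi(M)$ be zero?
\end{question}

A stronger form asks for the vanishing of all the $L^2$-Betti numbers $b^{(2)}_p(M)$ of the universal cover \cite[Conjecture 14.1]{Luck}. See \cite{LMR} for a survey. Positive answers often take the form $|\chi(M)|\le C_d\|M\|$, where $d=\dim M$. Such an inequality holds for affine manifolds with $C_d=2^{-d}$, by work of Sullivan and Smillie (see \cite{Sullivan,BM}). Kim and Wan give one for nonpositively curved $4$-manifolds \cite{KW}.

A \emph{convex projective manifold} is a quotient $\Omega/\Gamma$ of a properly convex domain $\Omega\subset\R\Pro^d$ by a discrete torsion-free group of projective automorphisms. Bucher, Francaviglia and Rago proved the inequality for closed manifolds of this kind with $C_d=\frac{d+2}{4}$ \cite[Theorem 1.2]{BFR}. Tamburelli then showed that these manifolds have positive simplicial volume exactly when $\Omega$ is indecomposable \cite{Tam2}, by an estimate which depends on $\Omega$. Our main result has a constant that tends to zero with the dimension. It also determines the sign of $\chi(M)$ and all the $L^2$-Betti numbers.

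\begin{theorem}\label{thm:main}
Let $M$ be a closed convex projective manifold of dimension $d\ge2$. Then $b_p^{(2)}(M)=0$ for all $p\neq d/2$. If $d$ is even, then
\[
0\;\le\;(-1)^{d/2}\chi(M)\;=\;b^{(2)}_{d/2}(M)\;\le\;\frac1d\,\|M\|.
\]
\end{theorem}

For $d=2$ the upper bound is an equality. We do not determine the best constant for $d\geq4$; see Section~\ref{sec:comments}.

The lower bound is the Hopf--Thurston conjecture for convex projective manifolds. It is recorded as open in \cite[Section 9.1]{BFR}, and Tamburelli proved it for $d=4$ \cite{Tam1}. The vanishing statement is the Singer conjecture for these manifolds. Recent preprints establish that conjecture in dimension four \cite{OAI} and for fundamental groups that virtually embed in right-angled Artin groups \cite{Choi}.

We deduce both statements from the next theorem. When $M$ is orientable, $\Gamma$ lifts canonically to $\SL(V)$, where $V=\R^{d+1}$.

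\begin{theorem}\label{thm:vanishing}
Let $M$ be a closed orientable convex projective $d$-manifold and let $0\le r\le\frac{d+1}{2}$. Then
\[
H^p(M;\Lambda^rV)=0\qquad\text{unless}\quad r\le p\le d-r.
\]
\end{theorem}

The idea of reading the sign of $\chi(M)$ from these groups is in \cite{Tam1}, where vanishing is proved for $p<r(d+1-r)/(d+1)$. For $r=d/2$ that range stops near $d/4$, while the sign requires all $p<d/2$.

The inequality of \cite{BFR} holds more generally for manifolds with an \emph{immersed straightening} \cite[Definition 2.6 and Theorem 1.5]{BFR}. In that setting we remove the dependence on the dimension.

\begin{theorem}\label{thm:immersed}
Every closed orientable smooth manifold $M$ with an immersed straightening satisfies $|\chi(M)|\le\|M\|$.
\end{theorem}

Let us describe the proofs. As in \cite{BFR}, an ordering of the vertices of a cycle gives a vector field that flows from lower to higher vertices. We perturb it by a generic vector $\xi_i$ at each vertex, in the manner of \cite{Sullivan}. Suppose that $\xi_i$ has $m_i$ negative coordinates in the basis formed by the edges of a simplex at its $i$-th vertex. After averaging over the orderings, this simplex contributes
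\[
\pm\frac1{d+1}\sum_{i=0}^d(-1)^{m_i}\binom{d}{m_i}^{-1}
\]
to the Euler characteristic. (Counting negative coordinates of a generic vector is the classical way to compute the $h$-vector of a simplicial fan.) The contribution is at most $1$ in absolute value, which gives Theorem~\ref{thm:immersed}. In a convex domain we can move the vertices to $\partial\Omega$ and take each $\xi_i$ in a supporting hyperplane. This rules out $m_i=0$ and $m_i=d$, and the bound drops to $1/d$.

For Theorem~\ref{thm:vanishing} we regard forms with exterior power coefficients as complex differential forms on the tube over the cone of $\Omega$. We then use the Bochner--Kodaira--Nakano identity, with the weight dictated by invariance under dilations. For $r<\frac{d+1}2$ this is an application of the Kodaira--Nakano theory of Hessian manifolds, which is due to Shima \cite{Shima}, goes back to Koszul \cite{Koszul}, and was extended by Akagawa \cite{Akagawa}. For $r=\frac{d+1}{2}$ the weight is trivial, and we use instead the exactness of the K\"ahler form, following Gromov \cite{Gr91}. We give the full argument in both cases.

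\section{Convex cones and supporting pairs}\label{sec:cones}

Until the end of Section~\ref{sec:sign}, $M=\Omega/\Gamma$ is a closed convex projective manifold of dimension $d\ge2$. Write $\Omega=\Pro(C)$, where $C\subset V=\R^{d+1}$ is an open convex cone whose closure contains no line. Then $\overline C\setminus\{0\}$ is convex. We identify $\Gamma$ with its unique lift that preserves $C$ and has determinants $\pm1$.

The numbers $\chi(M)$, $\|M\|$ and $b_p^{(2)}(M)$ are multiplicative under finite covers. We therefore assume that $\Gamma\le\SL(V)$, which means that $M$ is orientable. For $v\ne0$ we orient $V/\R v$ so that $v$ followed by a positive basis is a positive basis of $V$. For $v\in C$, the differential of $C\to\Omega$ identifies $V/\R v$ with $T_{[v]}\Omega$. This orients $M$.

Let $C^*\subset V^*$ be the open dual cone, and put
\[
F(x)\coloneqq\log\int_{C^*}e^{-\phi(x)}\,d\phi\qquad(x\in C).
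\]
We use the following classical facts of Koszul and Vinberg \cite[\S I.3]{FK}. The function $F$ is smooth with positive definite Hessian, and
\begin{equation}\label{eq:F}
F(gx)=F(x)-\log|\det g|
\end{equation}
for each linear automorphism $g$ of $C$. The map $x\mapsto-dF_x$ is an equivariant diffeomorphism $C\to C^*$. In particular $\Pro(C^*)/\Gamma$ is a convex projective manifold diffeomorphic to $M$, with holonomy representation $V^*$.

We call $\Gamma$ \emph{strongly irreducible} if each of its finite index subgroups acts irreducibly on $V$.

\begin{lemma}\label{lem:reducible}
If $d$ is even and $\Gamma$ is not strongly irreducible, then $\chi(M)=0$.
\end{lemma}

\begin{proof}
After passing to a finite cover, $\Gamma$ preserves a subspace $0\neq W\ne V$. Since $\dim V$ is odd, either $W$ or its annihilator has odd dimension. Exchanging $C$ and $C^*$ if necessary, we assume that $\dim W$ is odd.

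If $W$ met $C$, then $\Gamma$ would act freely and properly on $\Pro(W)\cap\Omega$, a contractible manifold of dimension less than $d$. This is impossible because $H_d(\Gamma;\R)\ne0$. Hence $W$ injects in $V/\R v$ for all $v\in C$, and the images form a subbundle of $TM$ of odd rank. On a cover of degree at most two this subbundle is orientable, and its real Euler class is zero. By the Whitney product formula, $\chi(M)=0$.
\end{proof}

\begin{definition}
A \emph{supporting pair} is a pair $(v,\phi)$ with $v\in\overline C\setminus\{0\}$, $\phi\in\overline{C^*}\setminus\{0\}$ and $\phi(v)=0$.
\end{definition}

\begin{lemma}\label{lem:avoid}
Suppose that $\Gamma$ is strongly irreducible. Given finitely many proper subspaces of $V$ and of $V^*$, there is a supporting pair $(v,\phi)$ such that neither $v$ nor $\phi$ lies in any of them.
\end{lemma}

\begin{proof}
We may assume that the subspaces are hyperplanes, defined by nonzero elements $\ell_a\in V^*$ and $u_b\in V$. A nonzero vector of $\partial C$ and a supporting hyperplane at it give one supporting pair $(v',\phi')$.

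Let $G$ be the identity component, for the Zariski topology, of the Zariski closure of $\Gamma$. The group $\Gamma_0=\Gamma\cap G$ has finite index in $\Gamma$, so it acts irreducibly on $V$ and on $V^*$. Thus the regular functions $g\mapsto\ell_a(gv')$ and $g\mapsto(g\phi')(u_b)$ are not identically zero on $G$. As $G$ is an irreducible variety and $\Gamma_0$ is Zariski dense in it, their product is nonzero at some $g\in\Gamma_0$. Take $(v,\phi)=(gv',g\phi')$.
\end{proof}

\section{The definition of the angle defect}\label{sec:defect}

\subsection{Sign patterns}
Let $X=(X_{ji})_{0\le j,i\le d}$ be a real matrix whose off-diagonal entries are nonzero. Its diagonal plays no role in this subsection. Put
\[
N_i\coloneqq\{j\ne i: X_{ji}<0\},\qquad m_i\coloneqq|N_i|,
\]
and define
\[
\theta(X)\coloneqq\sum_{i\,:\,N_i=\{0,\dots,i-1\}}(-1)^i,
\qquad
\bar\theta(X)\coloneqq\frac1{d+1}\sum_{i=0}^d(-1)^{m_i}\binom d{m_i}^{-1}.
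\]
For a permutation $\pi$ of $\{0,\dots,d\}$, let $X^\pi$ be the matrix with entries $X^\pi_{ji}=X_{\pi(j)\pi(i)}$.

\begin{lemma}\label{lem:average}
We have
\[
\frac1{(d+1)!}\sum_\pi\theta(X^\pi)=\bar\theta(X).
\]
Moreover $|\bar\theta(X)|\le1$. If $1\le m_i\le d-1$ for all $i$, then $|\bar\theta(X)|\le1/d$.
\end{lemma}

\begin{proof}
The index $l$ contributes $(-1)^l$ to $\theta(X^\pi)$ exactly when
\[
N_{\pi(l)}=\{\pi(0),\dots,\pi(l-1)\}.
\]
Fix $i=\pi(l)$. The condition says that $l=m_i$ and that $\pi$ lists first the elements of $N_i$, then $i$, then the remaining indices. There are $m_i!\,(d-m_i)!$ such permutations, which proves the formula. The bounds follow, because $\binom dm\ge1$ for $0\le m\le d$ and $\binom dm\ge d$ for $1\le m\le d-1$.
\end{proof}

\subsection{Marked vectors}

\begin{definition}\label{def:generic}
A \emph{marked vector} is a pair $x=(v,\xi)$ with $v\in\overline C\setminus\{0\}$ and $\xi\in V$. A tuple of marked vectors $x_i=(v_i,\xi_i)$, $0\le i\le d$, is \emph{generic} if $v_0,\dots,v_d$ is a basis of $V$ and the matrix $X$ defined by
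\[
\xi_i=\sum_jX_{ji}v_j
\]
has nonzero off-diagonal entries. A generic tuple is \emph{ideal} if $1\le m_i\le d-1$ for all $i$.

The \emph{angle defect} and the \emph{averaged angle defect} of a generic tuple are
\begin{align*}
\Theta(x_0,\dots,x_d)&\coloneqq\sgn\det(v_0,\dots,v_d)\;\theta(X),\\
\bar\Theta(x_0,\dots,x_d)&\coloneqq\sgn\det(v_0,\dots,v_d)\;\bar\theta(X).
\end{align*}
\end{definition}

The group $\Gamma$ acts on marked vectors, and all these notions are invariant under the diagonal action. Being generic does not depend on the order of the tuple. Lemma~\ref{lem:average} gives
\begin{equation}\label{eq:alt}
\bar\Theta(x_0,\dots,x_d)=\frac1{(d+1)!}\sum_\pi\sgn(\pi)\,\Theta(x_{\pi(0)},\dots,x_{\pi(d)}),
\end{equation}
and shows that $|\bar\Theta|\le1/d$ on ideal tuples.

\begin{proposition}\label{prop:ideal}
Suppose that $\Gamma$ is strongly irreducible, and let $S\subset\Gamma$ be finite. There are marked vectors $x_0,\dots,x_d$ such that $(\gamma_0x_0,\dots,\gamma_dx_d)$ is ideal whenever $\gamma_i^{-1}\gamma_j\in S$ for all $i,j$.
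\end{proposition}

\begin{proof}
By Lemma~\ref{lem:avoid} we can choose supporting pairs $(v_i,\phi_i)$, for $i=0,\dots,d$ in turn, so that
\begin{enumerate}
\item $v_i\notin\operatorname{span}(s_0v_0,\dots,s_{i-1}v_{i-1})$ for all $s_0,\dots,s_{i-1}\in S$;
\item $\phi_j(sv_i)\ne0$ and $\phi_i(sv_j)\ne0$ for all $j<i$ and $s\in S$.
\end{enumerate}
The numbers in (2) are then positive, since each $\phi_i$ is nonnegative on $\overline C$.

Fix $i$, and consider the finitely many subspaces
\[
\R v_i+\operatorname{span}(s_lv_l: l\ne i,j),\qquad j\ne i,\quad s_l\in S.
\]
Each has dimension at most $d$. Since $d\ge2$, each contains a vector on which $\phi_i$ is positive. So none of them contains the hyperplane $\ker\phi_i$, and we can pick $\xi_i\in\ker\phi_i$ outside all of them. Set $x_i=(v_i,\xi_i)$.

Now let $\gamma_0,\dots,\gamma_d$ be as in the statement. The vectors $\gamma_iv_i$ form a basis by (1). Write $\gamma_i\xi_i=\sum_jX_{ji}\gamma_jv_j$. By the choice of $\xi_i$, we have $X_{ji}\ne0$ for $j\ne i$. Applying $\phi_i\circ\gamma_i^{-1}$ gives
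\[
0=\sum_{j\ne i}X_{ji}\,\phi_i(\gamma_i^{-1}\gamma_jv_j).
\]
The factors $\phi_i(\gamma_i^{-1}\gamma_jv_j)$ are positive, so the numbers $X_{ji}$ with $j\ne i$ take both signs. That is, $1\le m_i\le d-1$.
\end{proof}

\section{Computing the Euler characteristic}\label{sec:computing}

Let $C_q(\Gamma)$ be the real vector space with basis the set of diagonal orbits $\Gamma\backslash\Gamma^{q+1}$, equipped with the $\ell^1$-norm. Its boundary operator is $\partial=\sum_i(-1)^i\partial_i$, where $\partial_i$ deletes the $i$-th entry. As $\Omega$ is contractible, the homology of this complex is canonically $H_*(M;\R)$. A chain $\sum a_\gamma[\gamma_0,\dots,\gamma_q]$ is \emph{alternating} if permuting the entries by $\pi$ multiplies the coefficient by $\sgn(\pi)$.

\begin{lemma}\label{lem:cycles}
For every $\eta>0$, the class $[M]$ is represented by an alternating cycle $z\in C_d(\Gamma)$ with $\|z\|_1\le\|M\|+\eta$. Every alternating cycle satisfies $\partial_iz=0$ for each $i$.
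\end{lemma}

\begin{proof}
Choose an equivariant map of sets $\Omega\to\Gamma$. Apply it to the vertices of singular simplices of $\Omega$, and then take the signed average over permutations. This is an equivariant chain map of free resolutions which preserves the augmentation and does not increase norms. It therefore induces the canonical isomorphism on homology, and the first claim follows. If $z$ is alternating, then $\partial_iz=(-1)^i\partial_0z$, so $\partial z=(d+1)\partial_0z$. This gives the second claim.
\end{proof}

\begin{theorem}\label{thm:formula}
Let $z=\sum_\gamma a_\gamma[\gamma_0,\dots,\gamma_d]$ be an alternating cycle representing $[M]$. Let $x_0,\dots,x_d$ be marked vectors such that $(\gamma_0x_0,\dots,\gamma_dx_d)$ is generic whenever $a_\gamma\neq0$. Then
\[
\chi(M)=\sum_\gamma a_\gamma\,\Theta(\gamma_0x_0,\dots,\gamma_dx_d)=\sum_\gamma a_\gamma\,\bar\Theta(\gamma_0x_0,\dots,\gamma_dx_d).
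\]
\end{theorem}

\begin{proof}
Write $x_i=(v_i,\xi_i)$.

\emph{Step 1: a vector bundle.} Let $J$ be the join of $d+1$ copies of the discrete set $\Gamma$. We write its points as $(t_0\gamma_0,\dots,t_d\gamma_d)$, where $t$ lies in the standard simplex $\Delta^d\subset\R^{d+1}$ and $\gamma_i$ is forgotten when $t_i=0$. The group $\Gamma$ acts freely on $J$. The quotient $Z$ is a $\Delta$-complex whose $d$-simplices are the orbits $[\gamma_0,\dots,\gamma_d]$. Since $\partial_iz=0$ for each $i$, the chain $z$ is a simplicial cycle of $Z$.

Define an equivariant map $v\colon J\to\overline C\setminus\{0\}$ by
\[
v(t_0\gamma_0,\dots,t_d\gamma_d)=\sum_it_i\gamma_iv_i.
\]
The spaces $V/\R v$ form an oriented vector bundle on $J$, which descends to a bundle $T$ on $Z$. We claim that its Euler class satisfies
\begin{equation}\label{eq:euler}
\langle e(T),[z]\rangle=\chi(M).
\end{equation}

Move all the $v_i$ along segments to one vector $o\in C$. The map $v$ stays in $\overline C\setminus\{0\}$, so the oriented isomorphism class of $T$ does not change. At the end, $v$ takes values in $C$ and induces a map $f\colon Z\to M$ with $T\cong f^*TM$. Sending $(\gamma_0,\dots,\gamma_q)$ to the singular simplex $t\mapsto[\sum t_i\gamma_io]$ is an equivariant chain map which preserves the augmentation. It induces the canonical isomorphism on homology, so $f_*[z]=[M]$. This proves \eqref{eq:euler}.

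\emph{Step 2: a section.} We return to the original vectors $v_i$. For $\e>0$, the formula
\[
s(t_0\gamma_0,\dots,t_d\gamma_d)=\sum_it_i\,\gamma_i(i\,v_i-\e\,\xi_i)\mod\R v
\]
defines a continuous section of $T$. Fix one of the finitely many simplices with $a_\gamma\ne0$, and let $X$ be the matrix of the generic tuple $(\gamma_ix_i)_i$. In the basis $(\gamma_iv_i)_i$ of $V$ we have
\[
v(t)=t,\qquad s(t)=At\mod\R t,\qquad A\coloneqq\operatorname{diag}(0,1,\dots,d)-\e X.
\]
The zeros of $s$ on this simplex are thus the eigenvectors of $A$ that lie in $\Delta^d$.

For small $\e$, the matrix $A$ has simple real eigenvalues $\lambda_0<\dots<\lambda_d$. First order perturbation shows that the $i$-th eigenline is spanned by
\[
e_i+\e\sum_{j\ne i}\frac{X_{ji}}{j-i}\,e_j+O(\e^2).
\]
For small $\e$ no coordinate of this vector is zero. Hence the eigenline misses $\partial\Delta^d$, and it meets the interior of $\Delta^d$ exactly when $N_i=\{0,\dots,i-1\}$.

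Let $t$ be such a zero. Both $T_t\Delta^d$ and the fibre of $T$ are identified with $\R^{d+1}/\R t$. The first identification preserves orientation, and the second has sign $\sgn\det(\gamma_0v_0,\dots,\gamma_dv_d)$. The derivative of $s$ at $t$ is the map induced by $A-\lambda_i$. Its determinant is $\prod_{j\ne i}(\lambda_j-\lambda_i)$, which has sign $(-1)^i$. So the indices of the zeros of $s$ in the simplex add up to $\Theta(\gamma_0x_0,\dots,\gamma_dx_d)$.

Choose one $\e$ that works for all simplices of $z$. The left side of \eqref{eq:euler} is the sum of these indices weighted by the coefficients $a_\gamma$. This proves the first equality.

\emph{Step 3: averaging.} Let $\pi$ be a permutation. The support of $z$ is invariant under permutations, so $x_{\pi(0)},\dots,x_{\pi(d)}$ also satisfy the hypothesis of the theorem. Apply the first equality to them, and replace the summation index $[\gamma_0,\dots,\gamma_d]$ by $[\gamma_{\pi(0)},\dots,\gamma_{\pi(d)}]$. Since $z$ is alternating,
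\[
\chi(M)=\sum_\gamma a_\gamma\,\sgn(\pi)\,\Theta(\gamma_{\pi(0)}x_{\pi(0)},\dots,\gamma_{\pi(d)}x_{\pi(d)}).
\]
By \eqref{eq:alt}, the average of these identities over $\pi$ is the second equality.
\end{proof}

\begin{corollary}\label{cor:upper}
We have $|\chi(M)|\le\frac1d\|M\|$.
\end{corollary}

\begin{proof}
We may assume that $\chi(M)\ne0$. Then $d$ is even, and $\Gamma$ is strongly irreducible by Lemma~\ref{lem:reducible}. Let $\eta>0$ and take $z$ as in Lemma~\ref{lem:cycles}. The elements $\gamma_i^{-1}\gamma_j$ with $a_\gamma\ne0$ form a finite set $S$. For the marked vectors given by Proposition~\ref{prop:ideal}, all the tuples in Theorem~\ref{thm:formula} are ideal. Therefore
\[
|\chi(M)|\le\frac1d\sum_\gamma|a_\gamma|\le\frac1d\big(\|M\|+\eta\big).
\]
Let $\eta$ tend to zero.
\end{proof}

\section{Cohomology with coefficients in exterior powers}\label{sec:vanishing}

In this section we prove Theorem~\ref{thm:vanishing}. Fix $r\le\frac{d+1}{2}$ and set
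\[
n\coloneqq d+1,\qquad q\coloneqq n-r,\qquad c\coloneqq1-\frac{2q}n\le0.
\]
Since $\Gamma\le\SL(V)$, the representations $\Lambda^rV$ and $\Lambda^qV^*$ are isomorphic.

Let $\delta$ be multiplication by $2$. Put $\wh\Gamma=\Gamma\times\langle\delta\rangle$ and $\wh M=C/\wh\Gamma$. By \eqref{eq:F}, the map $x\mapsto([x],F(x))$ induces a diffeomorphism $\wh M\cong M\times S^1$. Let $E$ be the flat bundle on $\wh M$ with fibre $\Lambda^qV^*\otimes\C$, where $\delta$ acts \emph{trivially} on the fibre. It is pulled back from $M$, and $\wh M\to M$ has a section. Hence
\begin{equation}\label{eq:inject}
H^p(M;\Lambda^rV)\otimes\C\quad\text{injects in}\quad H^p(\wh M;E).
\end{equation}

\subsection{Forms on the tube domain}
Let $\T=C+iV\subset\C^n$, with coordinates $z=x+iy$, and regard $F$ as a function on $\T$ that depends only on $x$. Set
\[
\omega\coloneqq i\partial\bar\partial F,\qquad h\coloneqq e^{-cF}.
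\]
The form $\omega$ is K\"ahler, because the Hessian of $F$ is positive definite. We view $h$ as a Hermitian metric on the trivial line bundle. Its curvature form is $-i\partial\bar\partial\log h=c\,\omega$. The group $\wh\Gamma$ and the translations by $iV$ act holomorphically on $\T$. By \eqref{eq:F} they preserve $\partial F$ and $\omega$, and they multiply $h$ by constants.

\begin{definition}
Let $\A^{a,b}$ be the space of smooth $(a,b)$-forms $\alpha$ on $\T$ which are invariant under $\Gamma$ and $iV$ and satisfy $\delta^*\alpha=2^q\alpha$. Put $\A=\bigoplus_{a,b}\A^{a,b}$.
\end{definition}

Write $E$-valued forms on $\wh M$ as equivariant forms on $C$, and let $(e^I)$ be the standard basis of $\Lambda^qV^*$. The rule
\begin{equation}\label{eq:dictionary}
\sum_{I,K}f_{IK}(x)\,dx^K\otimes e^I\;\longmapsto\;\sum_{I,K}f_{IK}(x)\,d\bar z^K\wedge dz^I
\end{equation}
identifies the $E$-valued $p$-forms with $\A^{q,p}$. The factor $2^q$ in the definition of $\A$ comes from $\delta^*dz^I=2^qdz^I$. Under \eqref{eq:dictionary}, the flat differential becomes $2\bar\partial$.

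The volume form of $\omega$ has the form $\rho(x)\,dx\,dy$. It is $\delta$-invariant, so $\delta^*(\rho\,dx)=2^{-n}\rho\,dx$. For $\alpha,\beta\in\A$, the pointwise product $\langle\alpha,\beta\rangle$ defined by $\omega$ depends only on $x$. The density $\langle\alpha,\beta\rangle\,h\,\rho\,dx$ on $C$ is $\Gamma$-invariant, and $\delta^*$ multiplies it by
\begin{equation}\label{eq:weights}
2^{2q}\cdot2^{cn}\cdot2^{-n}=1.
\end{equation}
This is the reason for the choice of $c$. We obtain an inner product on $\A$:
\[
(\alpha,\beta)\coloneqq\int_{\wh M}\langle\alpha,\beta\rangle\,h\,\rho\,dx.
\]

Let $\nabla'=\partial-c\,\partial F\wedge{}$ be the $(1,0)$-part of the Chern connection of $h$. Let $\bar\partial^*$ and $\nabla'^*$ be the formal adjoints on $\T$ with respect to $\omega$ and $h$. Multiplying $h$ by a constant changes none of these operators. They therefore commute with $\wh\Gamma$ and $iV$, and preserve $\A$.

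\begin{lemma}\label{lem:adjoint}
For $P\in\{\bar\partial,\nabla'\}$ and $\alpha,\beta\in\A$ we have $(P\alpha,\beta)=(\alpha,P^*\beta)$.
\end{lemma}

\begin{proof}
Let $\sigma_P$ be the symbol of $P$, so that $\sigma_P(df)=[P,f]$. Define a complex vector field $Y$ on $\T$ by $\zeta(Y)=\langle\sigma_P(\zeta)\alpha,\beta\rangle\,h$ for all covectors $\zeta$. Green's formula for a first order operator reads
\[
\big(\langle P\alpha,\beta\rangle-\langle\alpha,P^*\beta\rangle\big)\,h=\operatorname{div}Y.
\]
The coefficients of $Y$ do not depend on $y$. If $Y'$ is its component in the $x$-directions, then on $C$ we have
\[
(\operatorname{div}Y)\,\rho\,dx=d\big(\iota_{Y'}(\rho\,dx)\big).
\]
The form $\iota_{Y'}(\rho\,dx)$ is $\Gamma$-invariant, and it is $\delta$-invariant by the same count as in \eqref{eq:weights}. So it descends to the closed oriented manifold $\wh M$, and Stokes' theorem concludes.
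\end{proof}

\subsection{The vanishing theorem}
Put $L=\omega\wedge{}$, and
\[
\Delta''=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial,\qquad
\Delta'=\nabla'\nabla'^*+\nabla'^*\nabla'.
\]
We need three local facts of K\"ahler geometry \cite[VI.5, VI.6 and VII.1]{Demailly}. First, since the curvature of $h$ is $c\,\omega$, the Bochner--Kodaira--Nakano identity on $(a,b)$-forms reads
\begin{equation}\label{eq:BKN}
\Delta''=\Delta'+c\,(a+b-n).
\end{equation}
Second, $L$ commutes with $\Delta''$ when $c=0$. Third, $L$ is pointwise injective on forms of total degree less than $n$.

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $p<r$. Through \eqref{eq:dictionary}, our inner product is an $L^2$-product on the de Rham complex of $E$. By the Hodge theorem on the closed manifold $\wh M$ and Lemma~\ref{lem:adjoint}, each class of $H^p(\wh M;E)$ has a representative $\alpha\in\A^{q,p}$ with $\bar\partial\alpha=\bar\partial^*\alpha=0$. We show that $\alpha=0$. Note that $q+p-n=p-r<0$.

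Suppose that $r<n/2$, so that $c<0$. By \eqref{eq:BKN} and Lemma~\ref{lem:adjoint},
\[
0=(\Delta''\alpha,\alpha)=\|\nabla'\alpha\|^2+\|\nabla'^*\alpha\|^2+c\,(p-r)\|\alpha\|^2.
\]
Since $c\,(p-r)>0$, we get $\alpha=0$.

Suppose that $r=n/2$, so that $c=0$. Then $L\alpha\in\A$ satisfies $\Delta''L\alpha=0$, and so $\bar\partial^*L\alpha=0$ by Lemma~\ref{lem:adjoint}. The form $\beta=-i\,\partial F\wedge\alpha$ lies in $\A$, because $\partial F$ is invariant. It satisfies $\bar\partial\beta=L\alpha$. Hence
\[
\|L\alpha\|^2=(\beta,\bar\partial^*L\alpha)=0.
\]
As $\alpha$ has degree $p+q<n$, it follows that $\alpha=0$.

By \eqref{eq:inject}, we have proved that $H^p(M;\Lambda^rV)=0$ for $p<r$. The same result for the dual manifold $\Pro(C^*)/\Gamma\cong M$ gives $H^p(M;\Lambda^rV^*)=0$ for $p<r$. By Poincar\'e duality, $H^p(M;\Lambda^rV)=0$ for $p>d-r$.
\end{proof}

\section{The sign and the \texorpdfstring{$L^2$}{L2}-Betti numbers}\label{sec:sign}

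The Euler characteristic of $M$ with coefficients in a flat bundle is the rank of the bundle times $\chi(M)$. The case $r=d/2$ of Theorem~\ref{thm:vanishing} thus gives the sign at once.

\begin{corollary}\label{cor:sign}
If $d=2k$, then
\[
(-1)^k\binom{d+1}{k}\chi(M)=\dim H^k(M;\Lambda^kV)\ge0.
\]
\end{corollary}

To pass to $L^2$-Betti numbers we use two known results. Let $K$ be a finite connected complex with residually finite fundamental group $G$, and let $W$ be a finite-dimensional complex representation of $G$. With the diagonal action, $C_*(\widetilde K)\otimes W$ is a complex of finitely generated free $\C G$-modules. Write $b_p^{(2)}(K;W)$ for its $L^2$-Betti numbers. Let $(G_j)$ be a decreasing sequence of finite index normal subgroups with trivial intersection. Then
\begin{equation}\label{eq:approx}
\lim_{j\to\infty}\frac{\dim H_p(\widetilde K/G_j;W)}{[G:G_j]}=b_p^{(2)}(K;W)=\dim W\cdot b_p^{(2)}(K).
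\end{equation}
The first equality is L\"uck approximation over $\C$, proved by Jaikin-Zapirain \cite{JZ}. The second is a theorem of Boschheidgen and Jaikin-Zapirain \cite[Theorem 1.1]{BJZ}. Both results are proved for sofic groups, a class that contains the residually finite groups.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $\Gamma$ is finitely generated and linear, so it is residually finite by Malcev's theorem. Let $r=\lceil d/2\rceil$, which is at most $\frac{d+1}2$, and let $W=\Lambda^rV^*\otimes\C$. Each finite cover $M'$ of $M$ is a closed orientable convex projective manifold. For $p<r$, Theorem~\ref{thm:vanishing} gives
\[
H_p(M';W)^*\cong H^p(M';\Lambda^rV)\otimes\C=0.
\]
By \eqref{eq:approx}, $b_p^{(2)}(M)=0$ for all $p<d/2$.

We have $b^{(2)}_p(M)=b^{(2)}_{d-p}(M)$ and $\chi(M)=\sum_p(-1)^pb_p^{(2)}(M)$ by \cite[Theorem 1.35]{Luck}. Hence $b_p^{(2)}(M)=0$ for all $p\ne d/2$. For even $d$ it follows that $(-1)^{d/2}\chi(M)=b_{d/2}^{(2)}(M)\ge0$. The upper bound is Corollary~\ref{cor:upper}.
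\end{proof}

\section{Manifolds with an immersed straightening}\label{sec:immersed}

Let now $M$ be a closed oriented smooth $d$-manifold with an immersed straightening, and fix a Riemannian metric on it. We may assume that $d$ is even. By \cite[Lemma 3.10]{BFR}, the angle defect of an immersed simplex $\sigma\colon\Delta^d\to M$ in the sense of that paper is
\[
\Psi(\sigma)=\sgn(\sigma)\sum_{i=0}^d(-1)^i\mu\big(d\sigma_{e_i}(E_i)\big).
\]
Here $\sgn(\sigma)$ is the orientation sign, $E_i$ is the cone spanned by the vectors $(j-i)(e_j-e_i)$, and $\mu$ is the solid angle, normalised to have total mass one. The defect of a non-immersed simplex is zero.

Let $\bar\Psi$ be the signed average of $\Psi$ over the permutations of the vertices. Then
\begin{equation}\label{eq:BFR}
|\chi(M)|\le\sup_\sigma|\bar\Psi(\sigma)|\cdot\|M\|
\end{equation}
by \cite[Section 3.3 and Sections 6--7]{BFR}. Indeed, the argument there rests on two properties of $\Psi$. It satisfies the cocycle relation on the $d$-immersed $(d+1)$-simplices of \cite[Definition 2.4]{BFR}. It also takes the value $\chi(M)$ on a triangulation by immersed simplices, for any ordering of the vertices. Both properties pass to $\bar\Psi$: the first because alternation commutes with the coboundary, and the second by averaging over the orderings.

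\begin{proof}[Proof of Theorem~\ref{thm:immersed}]
Let $\sigma$ be an immersed $d$-simplex. At each vertex $\sigma(e_i)$ choose a uniformly distributed unit tangent vector $\xi_i$, and write
\[
\xi_i=\sum_{j\ne i}X_{ji}\,d\sigma_{e_i}(e_j-e_i).
\]
Almost surely all these coefficients are nonzero. In that case $\xi_i\in d\sigma_{e_i}(E_i)$ exactly when $N_i=\{0,\dots,i-1\}$. Thus $\Psi(\sigma)=\sgn(\sigma)\,\mathbb E\,\theta(X)$.

Reordering the vertices by $\pi$ multiplies $\sgn(\sigma)$ by $\sgn(\pi)$ and replaces $X$ by $X^\pi$. Lemma~\ref{lem:average} now gives
\[
|\bar\Psi(\sigma)|=|\mathbb E\,\bar\theta(X)|\le1,
\]
and \eqref{eq:BFR} concludes the proof.
\end{proof}

\section{Comments on sharpness}\label{sec:comments}

For even $d$, let $C_d$ be the smallest constant such that $|\chi(M)|\le C_d\|M\|$ for all closed convex projective $d$-manifolds. Let $\nu_d$ be the supremum of the volumes of geodesic simplices in hyperbolic $d$-space. A closed hyperbolic manifold satisfies $\|M\|=\operatorname{Vol}(M)/\nu_d$ by the theorem of Gromov and Thurston \cite{Gr82}. It also satisfies $|\chi(M)|=2\operatorname{Vol}(M)/\operatorname{Vol}(S^d)$. Hence
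\[
\frac{2\nu_d}{\operatorname{Vol}(S^d)}\le C_d\le\frac1d .
\]
Both sides equal $1/2$ for $d=2$. For $d=4$ they are approximately $0.02$ and $0.25$. We do not know $C_d$ for any $d\ge4$, nor whether it decays exponentially.

The lower bound in Theorem~\ref{thm:main} is attained in every even dimension, for instance by the tori covered by an open simplex. Question 1.3 of \cite{BFR} asks whether $\chi(M)\ne0$ when $d$ is even and $\Omega$ is indecomposable and not symmetric. For orientable $M$, Corollary~\ref{cor:sign} shows that this is equivalent to $H^{d/2}(M;\Lambda^{d/2}V)\ne0$. We leave this open, as well as Question~\ref{q:gromov} for general aspherical manifolds.

\end{document}
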